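\documentclass[12pt]{amsart}
\usepackage{times}
\usepackage[margin=1.2in]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{microtype}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\tree}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\act}{\curvearrowright}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\dist}{dist}

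\title{Elasticity of crossed products by virtually free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which C$^*$-algebras are crossed products of free, minimal, amenable Cantor actions of a given finitely generated, non-amenable, virtually free group. For the free group on $d$ generators, they are exactly the unital UCT Kirchberg algebras whose $K_1$-group is free abelian of rank at least $d$, with no restriction on $K_0$ or on the unit. If all compact metrizable spaces are allowed, the condition becomes that $K_1$ surjects onto $\Z^d$. For these groups, this settles a realization problem studied by Elliott and Sierakowski and by Suzuki. The main tool is a continuous form of edge sliding, which imposes any relation in $K_0$ without adding a generator to the group.
\end{abstract}

\maketitle

\section{Introduction}

An action $\Gamma \act X$ of a countable group on a compact metrizable space gives rise to a C$^*$-algebra, the reduced crossed product $C(X)\rtimes\Gamma$. A basic problem is to list the algebras which a given group produces. For minimal actions of $\Z$ on the Cantor set, Giordano, Putnam and Skau (\cite{GPS}) showed that they are the simple unital A$\mathbb{T}$-algebras of real rank zero with $K_1\cong\Z$.

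For non-amenable groups, the relevant class is that of \textbf{Kirchberg algebras}, the simple, separable, nuclear, purely infinite C$^*$-algebras. The unital ones which satisfy the universal coefficient theorem (\textbf{UCT}) are classified by the triple $(K_0,[1],K_1)$, by the Kirchberg--Phillips theorem (\cite{Phi}). R{\o}rdam and Sierakowski proved in \cite{RS} that every exact non-amenable group has a free, minimal, amenable Cantor action whose crossed product is such an algebra. It is now known that every free, minimal, amenable Cantor action of a non-amenable group has this property. This is due to Gardella, Geffen, Kranz and Naryshkin (\cite{GGKN}) for a class containing the hyperbolic groups, and to Elek and Tim\'ar (\cite{ET}) in general.

This leaves the question of \emph{which} Kirchberg algebras come from a given group. It was raised by the referee of \cite{RS} and taken up by Elliott and Sierakowski in \cite{ES}. Suzuki studied it in \cite{Suz1} as the analogue for free groups of the theorem of Giordano, Putnam and Skau. The known results are families of examples. The boundary action of $\F_d$ has $K_0\cong\Z^d\oplus\Z/(d-1)$ and $K_1\cong\Z^d$, by work of Spielberg (\cite{Spi}). Elliott and Sierakowski found actions of $\F_d$ with $K_0=0$. Suzuki constructed continuum many examples for each non-amenable virtually free group. For $\F_d$, these have $K_1\cong\Z^{\oplus\infty}$, and $K_0$ is the sum of a torsion-free group of infinite rank and a subgroup of $\Q/\Z$. Further examples appear in \cite{Suz2, Suz3, Kor}.

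General realization theorems are available when the dynamics may be chosen to fit the algebra. See Wu (\cite{Wu}) for stable algebras, Buss and Kranz (\cite{BK}) for partial actions, and Evington and Sibbel (\cite{EvS}) for principal groupoids. To our knowledge, however, the question has not been answered for any single non-amenable exact group. We answer it first for free groups.

\begin{theorem}\label{thm:introfree}
Let $2\leq d<\infty$ and let $A$ be a C$^*$-algebra.
\begin{enumerate}
\item $A$ is the crossed product of a free, minimal, amenable action of $\F_d$ on the Cantor set if and only if $A$ is a unital UCT Kirchberg algebra and $K_1(A)$ is free abelian of rank at least $d$.
\item $A$ is the crossed product of a free, minimal, amenable action of $\F_d$ on a compact metrizable space if and only if $A$ is a unital UCT Kirchberg algebra and $K_1(A)$ surjects onto $\Z^d$.
\end{enumerate}
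\end{theorem}

Infinite rank is allowed. The conditions on $K_1$ hold for all actions of $\F_d$, so no further Kirchberg algebra is gained by dropping freeness.

Finite subgroups create an obstruction which couples $K_0$ to $K_1$. Let $D(\Gamma)$ be the abelian group with one generator $\langle H\rangle$ for each conjugacy class of finite subgroups $H\leq\Gamma$, and with relations $\langle K\rangle=[H:K]\langle H\rangle$ for $K\leq H$. Let $b(\Gamma)$ be the rank of the abelianization of $\Gamma$. For a finitely generated abelian group $G$, let $\tau(G)$ be the least number of generators of its torsion subgroup.

\begin{theorem}\label{thm:introvf}
Let $\Gamma$ be a finitely generated, non-amenable, virtually free group. A C$^*$-algebra $A$ is the crossed product of a free, minimal, amenable action of $\Gamma$ on the Cantor set if and only if $A$ is a unital UCT Kirchberg algebra, $K_1(A)$ is free abelian, and there is a homomorphism $\varphi:D(\Gamma)\to K_0(A)$ with
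\[ \varphi(\langle 1\rangle)=[1_A] \qquad\text{and}\qquad \rank K_1(A)\geq b(\Gamma)+\tau(\ker\varphi). \]
\end{theorem}

Both theorems are proved in Section \ref{sec:main}. The guiding idea comes from Poulin's theorem (\cite{Pou}) that an ergodic, non-amenable, treeable equivalence relation of type III is generated by free actions of free groups of every rank at least two. Its proof uses edge sliding, in the tradition of \cite{Hjo, MT}. In type III, a theorem of Hopf matches any non-null set of edges with any non-null set of vertices, so an arbitrary family of extra edges can be slid into a tree of prescribed degree.

We use this mechanism to control $K$-theory. To identify the classes of two clopen sets $U$ and $W$ in $K_0$, one would like to add edges from $U$ to $W$, but that changes the group. We instead slide these edges into the tree on which the group already acts. Hopf's theorem fails for clopen sets, precisely because of $K_0$, so we build the required matching into the space. The main point, Theorem \ref{thm:slide}, is that this imposes the relation $[U]=[W]$ and no other. The same operation yields minimality. Amenability and freeness come from a second operation, which imposes no relation at all.

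Some of our bookkeeping has precedents. Tile sets and their resolutions are close to the separated graphs of Ara and Exel (\cite{AE1, AE2}), and connectedness conditions on finite graphs are used to construct minimal actions of free groups by Doucha, Melleray and Tsankov (\cite{DMT}). Part (2) of Theorem \ref{thm:introfree} is deduced from part (1) by blowing up an orbit, in the spirit of the non-homogeneous extensions of Deeley, Putnam and Strung (\cite{DPS}).

\section{Preliminaries on actions and tilings}

All compact spaces are non-empty and metrizable. An action $\Gamma\act X$ is \textbf{amenable} if there are continuous maps $\eta_r:X\to\Prob(\Gamma)$ with $\sup_x\|\eta_r(gx)-g\eta_r(x)\|_1\to0$ as $r\to\infty$, for each $g\in\Gamma$. The following two results reduce our problem to $K$-theory.

\begin{theorem}[{\cite[Theorems B and C]{GGKN}}]\label{thm:ggkn}
The crossed product of a free, minimal, amenable action of a non-amenable hyperbolic group on a compact space is a unital UCT Kirchberg algebra.
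\end{theorem}

\begin{theorem}[Kirchberg--Phillips, \cite{Phi}]\label{thm:kp}
Unital UCT Kirchberg algebras with isomorphic triples $(K_0,[1],K_1)$ are isomorphic.
\end{theorem}

From now on, $\Gamma$ is finitely generated, non-amenable and virtually free. In particular it is hyperbolic. By \cite{KPS}, it acts on a locally finite tree $\tree$ with finite stabilizers, finitely many orbits and no inversions. We write $\tree^0$ for the vertices and $\tree^1$ for the directed edges. An edge $\eps$ has origin $o(\eps)$, terminus $t(\eps)$ and reverse $\bar\eps$.

By collapsing edges of the quotient graph of groups, we may assume that the group of each non-loop edge is proper in both of its vertex groups. Each edge of the quotient then contributes at least $2$ to the degree in $\tree$ of each of its endpoints. If two vertices of degree $2$ were adjacent, the quotient would have a single edge and $\tree$ would be a line, contradicting non-amenability. Calling a vertex \textbf{branching} if its degree is at least $3$, we conclude:
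\begin{equation}\label{eq:deg}
\text{all degrees are at least $2$, and every edge has a branching endpoint.}
\end{equation}

\subsection{$K$-theory and the obstruction}

Suppose that $\Gamma$ acts on a zero-dimensional compact space $X$. Let $C_0(X)$ denote the group of $\Gamma$-invariant continuous functions $X\times\tree^0\to\Z$. Let $C_1(X)$ denote the group of $\Gamma$-invariant continuous functions $f:X\times\tree^1\to\Z$ with $f(x,\bar\eps)=-f(x,\eps)$. Define
\[ \partial:C_1(X)\to C_0(X),\qquad \partial f(x,p)=\sum_{o(\eps)=p}f(x,\eps), \]
and write $H_1(X)$ and $H_0(X)$ for its kernel and cokernel.

\begin{proposition}\label{prop:K}
If the finite subgroups of $\Gamma$ act freely on $X$, then $K_i(C(X)\rtimes\Gamma)\cong H_i(X)$ for $i=0,1$. The unit corresponds to the class of $|\Gamma_p|\cdot 1_{X\times\Gamma p}$, for any vertex $p$.
\end{proposition}
\begin{proof}
Pimsner's six-term exact sequence (\cite{Pim}) consists of the rows
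\[ \bigoplus_\eps K_i(C(X)\rtimes\Gamma_\eps)\longrightarrow\bigoplus_p K_i(C(X)\rtimes\Gamma_p)\longrightarrow K_i(C(X)\rtimes\Gamma), \]
joined by boundary maps. The sums run over the edges and vertices of the quotient graph, and the first map is the difference of the maps induced by the two embeddings of an edge group.

A finite group $H$ acting freely on $X$ has a clopen fundamental domain $\Omega$, so $C(X)\rtimes H\cong M_{|H|}(C(\Omega))$. Hence its $K_1$-group vanishes, and $[1_Y]\mapsto\sum_{h\in H}1_{hY}$ identifies its $K_0$-group with $C(X,\Z)^H$. An inclusion $K\leq H$ induces $f\mapsto\sum_{h\in H/K}hf$. Thus, for $i=0$, the first map above is $\partial$ up to sign, and the result follows.
\end{proof}

Let $C_*(\tree)\subset C_*(X)$ be the subcomplex of functions which do not depend on $x$, and let $H_*(\tree)$ denote its homology.

\begin{lemma}\label{lem:base}
We have $H_1(\tree)\cong\Z^{b(\Gamma)}$ and $H_0(\tree)\cong D(\Gamma)$. The class of $|\Gamma_p|\cdot1_{\Gamma p}$ corresponds to $\langle1\rangle$.
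\end{lemma}
\begin{proof}
For $f_\eps=1_{\Gamma\eps}-1_{\Gamma\bar\eps}$ we have
\[ \partial f_\eps=[\Gamma_{o(\eps)}:\Gamma_\eps]\,1_{\Gamma o(\eps)}-[\Gamma_{t(\eps)}:\Gamma_\eps]\,1_{\Gamma t(\eps)}. \]
In the rational bases $|\Gamma_\eps|f_\eps$ and $|\Gamma_p|1_{\Gamma p}$, this is the boundary map of the quotient graph. The first Betti number of that graph is $b(\Gamma)$, since the vertex groups are finite. This gives the first claim.

The formula also shows that $1_{\Gamma p}\mapsto\langle\Gamma_p\rangle$ defines a map $H_0(\tree)\to D(\Gamma)$. Its inverse sends $\langle H\rangle$ to the class of $[\Gamma_p:H]1_{\Gamma p}$, where $p$ is any vertex fixed by $H$. This class does not depend on $p$, by the same formula and because the fixed set of $H$ is a subtree.
\end{proof}

\begin{corollary}\label{cor:nec}
Suppose that the finite subgroups of $\Gamma$ act freely on $X$, and let $A=C(X)\rtimes\Gamma$. Then $K_1(A)$ is free abelian, and there is $\varphi:D(\Gamma)\to K_0(A)$ as in Theorem \ref{thm:introvf}.
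\end{corollary}
\begin{proof}
The group $C(X,\Z)$ is free abelian, and evaluation at a point splits off the constants. Hence $Q_*=C_*(X)/C_*(\tree)$ consists of free abelian groups, and $H_1(Q)$ is free. Let $\varphi:H_0(\tree)\to H_0(X)$ be induced by the inclusion. The long exact sequence shows that $H_1(\tree)$ embeds in $H_1(X)$, with a quotient $R$ fitting in an exact sequence
\[ 0\longrightarrow R\longrightarrow H_1(Q)\longrightarrow\ker\varphi\longrightarrow0. \]
So $R$ is free and $H_1(X)\cong\Z^{b(\Gamma)}\oplus R$. For each prime $q$, the group $\Tor(\ker\varphi,\Z/q)$ embeds in $R/qR$. Maximizing over $q$ gives $\rank R\geq\tau(\ker\varphi)$.
\end{proof}

\subsection{Tile sets}

Our actions will be inverse limits of spaces of tilings of $\tree$.

\begin{definition}
A \textbf{tile set} $T$ consists of:
\begin{itemize}
\item a finite non-empty set $V_p$ of \textbf{tiles} for each vertex $p$;
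\item a finite set $E_\eps=E_{\bar\eps}$ of \textbf{colors} for each undirected edge;
\item a surjection $c_\eps:V_{o(\eps)}\to E_\eps$ for each directed edge $\eps$;
\item free actions of $\Gamma$ on the disjoint union of the $V_p$ and on that of the $E_\eps$, with $gV_p=V_{gp}$, $gE_\eps=E_{g\eps}$ and $c_{g\eps}(gv)=gc_\eps(v)$.
\end{itemize}
Tiles $v\in V_{o(\eps)}$ and $w\in V_{t(\eps)}$ \textbf{match} if $c_\eps(v)=c_{\bar\eps}(w)$. A \textbf{tiling} is an element of $\prod_pV_p$ whose adjacent tiles match.
\end{definition}

The tilings form a compact space $X(T)$, on which $\Gamma$ acts by $(gx)(gp)=g\,x(p)$. Since the maps $c_\eps$ are onto, a matching family of tiles on a subtree extends to a tiling. A tile is called branching if its vertex is.

An \textbf{arrow} is a pair $(\eps,e)$ with $e\in E_\eps$, and its reverse is $(\bar\eps,e)$. Write $(\eps,e)\to(\eps',e')$ if $t(\eps)=o(\eps')$, $\eps'\neq\bar\eps$, and some tile $v$ has $c_{\bar\eps}(v)=e$ and $c_{\eps'}(v)=e'$. A sequence of such steps is a \textbf{path}, and the reverse of a path is a path. We call $T$ \textbf{irreducible} if for all arrows $\alpha,\beta$ there is a path from $\alpha$ to a translate of $\beta$. Every arrow has a successor, so this path can then be taken as long as we like.

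For an abelian group $k$, let $C_0(T;k)$ be the group of invariant $k$-valued functions on tiles. Let $C_1(T;k)$ be the group of invariant $k$-valued functions on arrows which change sign under reversal. For $v\in V_p$, put
\[ \partial f(v)=\sum_{o(\eps)=p}f(\eps,c_\eps(v)). \]
We omit $k$ when $k=\Z$. The groups $C_i(T)$ are free of finite rank, and $C_i(T;k)=C_i(T)\otimes k$. Their homology is denoted $H_*(T)$. For an invariant set of tiles $U$, write $[U]\in H_0(T)$ for the class of $1_U$, and write $[v]$ for $[\Gamma v]$.

\begin{lemma}\label{lem:T0}
There is an irreducible tile set $T_0$ with $C_*(T_0)=C_*(\tree)$.
\end{lemma}
\begin{proof}
Take one free $\Gamma$-orbit of tiles over each orbit of vertices, and one free orbit of colors over each orbit of undirected edges. For one $\eps$ in each orbit of directed edges, choose a $\Gamma_\eps$-equivariant map $c_\eps:V_{o(\eps)}\to E_\eps$, and extend equivariantly. Such a map exists because $\Gamma_\eps$ acts freely on the source, and it is onto because $\Gamma_\eps$ acts transitively on the target. Clearly $C_*(T_0)=C_*(\tree)$.

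Any geodesic of $\tree$ carries a path of arrows with a prescribed first color, and all arrows over a given directed edge are translates of each other. It therefore suffices to join any directed edge to a translate of any other by a non-backtracking path. Consider the finite graph $\Lambda\backslash\tree$, where $\Lambda\leq\Gamma$ is free of finite index. The non-backtracking random walk on its directed edges is doubly stochastic, so reachability is an equivalence relation. All edges entering or leaving a given branching vertex are equivalent. Their class is thus closed under reversal, and by connectedness it contains every edge.
\end{proof}

A \textbf{refinement} of $T$ is a tile set $T'$ with equivariant surjections $V'_p\to V_p$ and $E'_\eps\to E_\eps$ which commute with the maps $c_\eps$. It induces an equivariant map $X(T')\to X(T)$, which need not be onto. It also induces an inclusion $C_*(T)\subset C_*(T')$, whose quotient consists of free abelian groups.

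\begin{definition}
A refinement $T'$ of $T$ is \textbf{neutral} if $H_0(T)\to H_0(T')$ is injective with free cokernel and $H_1(T)\to H_1(T')$ is bijective. It \textbf{kills} the class $\kappa\in H_0(T)$ if:
\begin{itemize}
\item $H_0(T)\to H_0(T')$ has kernel $\Z\kappa$ and free cokernel;
\item $H_1(T)\to H_1(T')$ is injective, with cokernel $0$ if $\kappa$ has infinite order and cokernel $\Z$ if $\kappa$ has finite order.
\end{itemize}
\end{definition}

Neutral refinements are closed under composition. A neutral refinement, followed by one which kills the image of $\kappa$, kills $\kappa$.

\begin{lemma}\label{lem:crit}
Let $T'$ refine $T$, and let $\omega\in C_1(T')$ satisfy $\partial\omega\in C_0(T)$. Suppose that for every field $k$ and every $f\in C_1(T';k)$,
\[ \partial f\in C_0(T;k)\ \Longrightarrow\ f\in C_1(T;k)+k\omega. \]
If $\omega=0$, then $T'$ is neutral. If $\omega$ maps to a member of a basis of $C_1(T')/C_1(T)$, then $T'$ kills the class of $\partial\omega$ in $H_0(T)$.
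\end{lemma}
\begin{proof}
Let $Q_*=C_*(T')/C_*(T)$. The map $Q_1/\Z\omega\to Q_0$ is a map between free abelian groups of finite rank which is injective after tensoring with any field. By the Smith normal form, it is injective with free cokernel. So $H_1(Q)=\Z\omega$ and $H_0(Q)$ is free. Now apply the long exact sequence, whose connecting map sends $\omega$ to the class of $\partial\omega$.
\end{proof}

We need two elementary refinements. To \textbf{split} a tile $v$, add a new free orbit of tiles $\Gamma v'$ over $\Gamma v$, with the same colors. This preserves irreducibility. It is neutral, with $H_0(T')=H_0(T)\oplus\Z[v']$. Here and below, a class of $H_0(T)$ keeps its name in a refinement, so that $[v]$ now stands for all tiles over $\Gamma v$.

The \textbf{resolution} of $T$ has as tiles at $p$ the matching families of tiles on $p$ and its neighbors. Its colors on an edge are the matching pairs of tiles at the endpoints, and its maps $c_\eps$ are given by restriction. We write its arrows as $(\eps;v,w)$, where $v\in V_{o(\eps)}$ and $w\in V_{t(\eps)}$.

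\begin{lemma}\label{lem:res}
The resolution of an irreducible tile set is an irreducible neutral refinement.
\end{lemma}
\begin{proof}
Suppose that $\partial f\in C_0(T;k)$. Changing the tile at one neighbor of $p$ changes only one color at $p$, so $f(\eps;v,w)$ does not depend on $w$. By reversal it does not depend on $v$ either, as long as $v$ and $w$ match. Thus it depends only on their common color, and Lemma \ref{lem:crit} applies with $\omega=0$.

Given arrows $(\eps;v,w)$ and $(\eta;v',w')$, choose $\eps'\neq\bar\eps$ leaving $t(\eps)$ and $\eta'\neq\bar\eta$ entering $o(\eta)$. Take a path in $T$ from $(\eps',c_{\eps'}(w))$ to some $g(\eta',c_{\bar\eta'}(v'))$. The tiles witnessing its steps give a matching sequence $v,w,\dots,gv',gw'$ along a geodesic. This is the required path in the resolution.
\end{proof}

\begin{lemma}\label{lem:limit}
Let $T_0,T_1,\dots$ be successive refinements, infinitely many of which are resolutions, and let $X=\varprojlim X(T_n)$. Then the sets $\{x\in X:x_n(p)=v\}$, where $v$ is a tile of $T_n$ at $p$, are non-empty and form a basis of $X$. Moreover, $H_i(X)=\varinjlim H_i(T_n)$.
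\end{lemma}
\begin{proof}
Choose successive lifts $v_m$ of $v$ for $m\geq n$. The sets $\{y\in X(T_m):y(p)=v_m\}$ form an inverse system of non-empty compact sets, so $v$ occurs in a point of $X$. It follows that the natural chain maps $C_*(T_n)\to C_*(X)$ are injective.

If $R$ resolutions occur between $T_n$ and $T_m$, then $x_m(p)$ determines $x_n$ on the ball of radius $R$ around $p$. After one more resolution, so does the color of any edge at $p$. This gives the claim about the basis. Since $\tree$ has finitely many orbits of vertices and edges, it also shows that $C_*(X)$ is the union of the $C_*(T_n)$.
\end{proof}

\section{Sliding edges into a fixed tree}

\begin{theorem}\label{thm:slide}
Let $T$ be an irreducible tile set, and let $U,W$ be disjoint, non-empty, invariant sets of branching tiles. There is an irreducible refinement $T'$ such that:
\begin{itemize}
\item $T'$ kills $[U]-[W]$;
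\item every tiling of $T'$ determines a bijection from the vertices whose tile lies over $U$ to the vertices whose tile lies over $W$, and the geodesics joining matched vertices are edge-disjoint.
\end{itemize}
\end{theorem}
\begin{proof}
A \textbf{wire} is a matching sequence of tiles $(v_0,\dots,v_\ell)$ along a geodesic, with $v_0\in U$ and $v_\ell\in W$. The interior tiles are unrestricted. Let $u\in U$ and $w\in W$, let $\eps$ leave the vertex of $u$, and let $\eta$ enter the vertex of $w$. By irreducibility, some wire starts at $u$ through $\eps$ and ends at $gw$ through $g\eta$, for some $g\in\Gamma$. Fix an invariant set $\mathcal P$ of wires, made of finitely many orbits, which contains such a wire for every choice of $(u,\eps)$ and $(w,\eta)$. Only finitely many members of $\mathcal P$ visit any given vertex.

The colors of $T'$ over $e\in E_\eps$ are a \textbf{blank} color $(e,*)$ and the pairs $(e,P)$, where $P\in\mathcal P$ crosses $\eps$, in either direction, with color $e$. The tiles of $T'$ over $v\in V_p$ are the pairs $(v,\mathcal Q)$, where $\mathcal Q\subset\mathcal P$ satisfies:
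\begin{itemize}
\item every wire of $\mathcal Q$ contains $v$, and no two of them share an edge at $p$;
\item if $v\in U$, then exactly one wire of $\mathcal Q$ starts at $v$;
\item if $v\in W$, then exactly one wire of $\mathcal Q$ ends at $v$.
\end{itemize}
The color of $(v,\mathcal Q)$ on $\eps$ is $(c_\eps(v),P)$ if $P\in\mathcal Q$ crosses $\eps$. It is $(c_\eps(v),*)$ if there is no such wire. We make three observations.
\begin{enumerate}
\item[(a)] Given $v\in V_p$ and two edges at $p$, some tile over $v$ is blank on both. If $v\notin U\cup W$, take $\mathcal Q=\emptyset$. Otherwise $p$ is branching, and we take a single wire which starts or ends at $v$ through a third edge.
\item[(b)] If $v$ is an interior tile of $P\in\mathcal P$, there is $\mathcal Q\not\ni P$ such that both $(v,\mathcal Q)$ and $(v,\mathcal Q\cup\{P\})$ are tiles. Indeed, apply (a) to the two edges of $P$ at $v$.
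\item[(c)] If $v$ is the first or last tile of $P\in\mathcal P$, then $(v,\{P\})$ is a tile, since $U\cap W=\emptyset$.
\end{enumerate}
In particular, every color occurs at both ends of its edge, and $T'$ is a refinement of $T$.

By (a), every path of $T$ lifts to a path of blank arrows. Starting from a non-blank arrow, we can follow its wire to one of its ends by (b), and then leave through a blank arrow by (c). By reversal, every arrow can also be reached from a blank one. So $T'$ is irreducible.

Define $\omega\in C_1(T')$ to be $0$ on blank arrows. On the other arrows, let it be $1$ or $-1$ according to whether the arrow points along or against its wire. Then $\partial\omega=1_U-1_W$. The chains which vanish on blank arrows form a complement of $C_1(T)$ in $C_1(T')$. As $\omega$ is such a chain and takes the value $1$, it maps to a member of a basis of $C_1(T')/C_1(T)$.

Now let $f\in C_1(T';k)$ satisfy $\partial f\in C_0(T;k)$. After subtracting an element of $C_1(T;k)$, we may assume that $f$ vanishes on blank arrows. Comparing the two tiles in (b) shows that $f$ takes the same value on consecutive arrows pointing along a wire $P$. Call this value $f(P)$. If $P$ goes from $u$ to $w$, then (c) gives
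\[ \partial f(u)=f(P)=-\partial f(w). \]
Thus $f(P)$ is determined by the orbit of $u$, and also by the orbit of $w$. Every pair of orbits occurs, so $f(P)$ is constant and $f\in k\omega$. By Lemma \ref{lem:crit}, $T'$ kills $[U]-[W]$.

Finally, a wire which appears at one vertex of a tiling appears along its whole length, because the colors record it. The wires which appear give the required bijection.
\end{proof}

\begin{remark}
To see the sliding, fix a tiling of $T'$ and let $H$ be the forest obtained from $\tree$ by deleting the first edge of each wire. Add to $H$ a new edge between the two ends of each wire. The result is a tree which contains a matching from $U$ to $W$, and sliding the terminal endpoints of the new edges along $H$ turns it back into $\tree$. This is the move of \cite[Section 3]{Pou}. As in that paper, no comparison between the sizes of $U$ and $W$ is needed, because no invariant measure has to be preserved.
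\end{remark}

\begin{corollary}\label{cor:kill}
Let $T$ be irreducible. Every $\kappa\in H_0(T)$ is killed by some irreducible refinement.
\end{corollary}
\begin{proof}
We are free to pass to irreducible neutral refinements first. Let $v$ be a tile at a vertex of degree $2$, and let $\eps$ leave that vertex. By \eqref{eq:deg}, $t(\eps)$ is branching. In the resolution, let $f$ equal $1$ on the arrows of the form $(g\eps;gv,w)$, equal $-1$ on their reverses, and vanish elsewhere. Since $\Gamma$ acts freely on tiles, $\partial f$ agrees with $1_{\Gamma v}$ on all non-branching tiles. So, after resolving, $\kappa$ is represented by a function supported on branching tiles. After a splitting, we may also assume that there are at least two orbits of branching tiles.

Write $\kappa=\sum_{i=1}^Ns_i[v_i]$, where $s_i=\pm1$ and the $v_i$ are branching tiles, with repetitions allowed. By adding and subtracting a term, we arrange that both signs occur. For each $i$, choose a branching tile of $T$ outside $\Gamma v_i$ and split off a new copy $w_i$ of it. The orbits $\Gamma w_i$ are distinct, and the homology in degree $0$ is now
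\[ H_0(T)\oplus\bigoplus_{i=1}^N\Z\big([v_i]-[w_i]\big). \]
For $i=1,\dots,N$ in turn, apply Theorem \ref{thm:slide} to the tiles over $\Gamma v_i$ and the tiles over $\Gamma w_i$. Each step removes one of the displayed infinite cyclic summands, adds a free summand, and leaves $H_1$ unchanged. We obtain a neutral refinement of $T$ in which $[w_i]=[v_i]$ for all $i$.

Let $U$ consist of the tiles over the $\Gamma w_i$ with $s_i=1$, and $W$ of the tiles over the $\Gamma w_i$ with $s_i=-1$. Then $[U]-[W]=\kappa$, and one more application of Theorem \ref{thm:slide} concludes.
\end{proof}

\begin{corollary}\label{cor:min}
Let $T$ be irreducible and let $v$ be a tile. There is an irreducible neutral refinement, each of whose tilings contains a tile over $\Gamma v$.
\end{corollary}
\begin{proof}
If $v$ is not branching, pass to the resolution and replace $v$ by a tile at a neighboring vertex which records $v$. So assume that $v$ is branching. If all branching tiles lie in $\Gamma v$, there is nothing to do. Otherwise, split off a copy $v'$ of $v$. Apply Theorem \ref{thm:slide} to $W=\Gamma v'$ and the set $U$ of branching tiles which are not over $\Gamma v$. The class $[U]-[v']$ generates an infinite cyclic complement of $H_0(T)$, so the composite refinement is neutral. Every tiling contains a tile over $\Gamma v$ or over $U$. In the second case, it also contains a tile over $W$.
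\end{proof}

\section{Orienting the tree outside a sparse set}

The usual way to make an action amenable is to take its product with the boundary of $\tree$, which amounts to orienting all edges towards an end. This imposes relations in $K_0$: for $\F_d$, it forces $(d-1)[1]=0$. We avoid these relations by allowing the orientation to be arbitrary at a sparse set of vertices.

\begin{proposition}\label{prop:amen}
Let $T$ be irreducible and let $r\geq1$ be an integer. There is an irreducible neutral refinement $T'$ such that:
\begin{enumerate}
\item no element of $\Gamma$ with translation length in $\{1,\dots,r\}$ fixes a tiling of $T'$;
\item there are continuous maps $X(T')\to\Prob(\tree^0)$, $x\mapsto\nu^x_p$, for $p\in\tree^0$, which satisfy $\nu^{gx}_{gp}=g\nu^x_p$, and $\|\nu^x_p-\nu^x_q\|_1\leq3/r$ whenever $p$ and $q$ are adjacent.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $n=2r+2$. A \textbf{label} of an undirected edge $\{\eps,\bar\eps\}$ consists of an orientation, a height in $\Z/n$, and two counters $\rho(\eps),\rho(\bar\eps)\in\{0,\dots,n\}$. A color of $T'$ is a color of $T$ together with a label. A tile of $T'$ at $p$ consists of a tile of $T$, a label for each edge at $p$, and one of two types, subject to the following rules.
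\begin{itemize}
\item At a \textbf{regular} tile, exactly one edge is oriented away from $p$. If its height is $h$, then all other edges at $p$ have height $h+1$. Moreover, $\rho(\eps')\geq\rho(\eps)-1$ whenever $t(\eps)=p=o(\eps')$ and $\eps'\neq\bar\eps$.
\item At a \textbf{singular} tile, $\rho(\eps)=n$ and $\rho(\bar\eps)=0$ whenever $o(\eps)=p$. Orientations and heights are arbitrary.
\end{itemize}
For $o(\eps)=p$, call $\rho(\eps)$ an outward counter and $\rho(\bar\eps)$ an inward counter. An edge with outward counter $n$ and inward counter $0$ satisfies every inequality at $p$ in which it is involved. By using these counters on all other edges, we can extend any label of one edge to a regular tile, over any tile of $T$. So $T'$ is a refinement.

To prove neutrality, suppose that $\partial f\in C_0(T;k)$. In the regular tile just described, the inward counter of the given edge can be changed at will while everything else is kept. Applying this at both ends of an edge shows that $f$ does not depend on the counters. At a singular tile, the orientation and height of any one edge can be changed at will, so $f$ does not depend on these either. Thus $f\in C_1(T;k)$, and Lemma \ref{lem:crit} applies.

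To prove irreducibility, it suffices to lift a path $\alpha_0,\dots,\alpha_N$ of $T$, where $N\geq2n+1$, with prescribed labels on $\alpha_0$ and $\alpha_N$. Make the vertex between $\alpha_n$ and $\alpha_{n+1}$ singular and the other interior vertices regular. Move from $\alpha_0$ towards the singular vertex. At each step, lower the forward counter by one unless it is $0$, raise the backward counter by one unless it is $n$, and continue the orientation and height in any way allowed at a regular tile. On arrival, the counters have the values required by a singular tile. Do the same from $\alpha_N$, moving backwards. A singular tile puts no condition on orientations and heights, so the two halves fit together.

Now fix a tiling $x$ of $T'$, and let $S$ be its set of singular vertices. Consider a geodesic of length $\ell\geq1$ between points of $S$, whose interior vertices are regular. Its forward counter starts at $n$, drops by at most one at each interior vertex, and ends at $0$. Hence $\ell>n$, so distinct points of $S$ are at distance greater than $n$.

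For (1), suppose that $gx=x$ and that $g$ has translation length $\ell\in\{1,\dots,r\}$. Then the axis of $g$ avoids $S$, so no vertex of the axis has both of its axis edges oriented away from it. By periodicity, all edges of the axis are oriented in the same direction. The height drops by one at each step in this direction. Thus $n$ divides $\ell$, a contradiction.

For (2), let $\theta(p)$ be the other endpoint of the edge oriented away from $p$ if $p\notin S$, and let $\theta(p)=p$ if $p\in S$. Put
\[ \mu_p=\frac1n\sum_{j=0}^{n-1}\delta_{\theta^j(p)},\qquad \lambda_p=\min\Big\{1,\max\Big\{0,\frac{r+1-\dist(p,S)}{r}\Big\}\Big\}, \]
with $\lambda_p=0$ if $S$ is empty. At most one point $z(p)\in S$ lies within distance $r+1$ of $p$, and there is one if $\lambda_p>0$. Define
\[ \nu^x_p=\lambda_p\,\delta_{z(p)}+(1-\lambda_p)\,\mu_p. \]
This is equivariant, and it depends only on the tiles within distance $n$ of $p$.

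Let $p$ and $q$ be adjacent. If one of them is in $S$, then $\nu^x_p$ and $\nu^x_q$ are both the point mass at that vertex. Otherwise, one is the image of the other under $\theta$, so $\|\mu_p-\mu_q\|_1\leq2/n\leq1/r$. This settles the case $\lambda_p=\lambda_q=0$. In the remaining case, $z(p)$ and $z(q)$ are defined and equal, and
\[ \nu^x_p-\nu^x_q=(\lambda_p-\lambda_q)(\delta_{z(p)}-\mu_p)+(1-\lambda_q)(\mu_p-\mu_q) \]
has norm at most $2/r+1/r$.
\end{proof}

\section{Elasticity of $K$-theory}\label{sec:main}

\begin{theorem}\label{thm:main}
Let $G$ be a countable abelian group, let $\varphi:D(\Gamma)\to G$ be a homomorphism, and let $j\in\{0,1,\dots,\infty\}$. There is a free, minimal, amenable action of $\Gamma$ on the Cantor set $X$ such that $A=C(X)\rtimes\Gamma$ satisfies
\[ \big(K_0(A),[1_A],K_1(A)\big)\cong\big(G,\ \varphi(\langle1\rangle),\ \Z^{\oplus(b(\Gamma)+\tau(\ker\varphi)+j)}\big). \]
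\end{theorem}
\begin{proof}
We construct successive irreducible refinements $T_n$, together with compatible homomorphisms $\varphi_n:H_0(T_n)\to G$. Start from the tile set $T_0$ of Lemma \ref{lem:T0} and from $\varphi_0=\varphi$, using Lemma \ref{lem:base}. Each step will be neutral or will kill some $\kappa\in\ker\varphi_n$. Accordingly, $H_0(T_{n+1})$ will be the direct sum of $H_0(T_n)$, or of $H_0(T_n)/\Z\kappa$, with a free abelian group. Unless we say otherwise, $\varphi_{n+1}$ is induced by $\varphi_n$ on the first summand and is zero on the second.

Let $n_0=\tau(\ker\varphi)$. In the first $n_0$ steps, use Corollary \ref{cor:kill} to kill, one after the other, the images of $n_0$ generators of the torsion subgroup of $\ker\varphi$. They have finite order, so each step adds a summand $\Z$ to $H_1$. Afterwards $H_1(T_{n_0})\cong\Z^{b(\Gamma)+n_0}$, and $\ker\varphi_{n_0}$ is torsion-free.

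From then on, each step carries out one of the following tasks on the current tile set $T_n$.
\begin{enumerate}
\item Pass to the resolution.
\item For a given $r$, apply Proposition \ref{prop:amen}.
\item For a given tile of some $T_m$ with $m\leq n$, apply Corollary \ref{cor:min} to a tile of $T_n$ over it.
\item For a given $a\in G$, split off a copy $v'$ of some tile and set $\varphi_{n+1}([v'])=a$.
\item For a given element of $\ker\varphi_m$ with $m\leq n$, let $\xi$ be its image in $H_0(T_n)$. If $\xi=0$, do nothing. Otherwise, write $\xi$ as a multiple of a member $\kappa$ of a basis of $\ker\varphi_n$, and kill $\kappa$.
\item Kill the class $0$.
\end{enumerate}
The kernel of $\varphi_n$ remains torsion-free, hence free of finite rank, so that (5) makes sense. Indeed, the other tasks do not change the torsion subgroup of $H_0$ or the homomorphism on it. In (5), the new kernel is the sum of $(\ker\varphi_n)/\Z\kappa$ and a free group. Tasks (1)--(5) leave $H_1$ unchanged, since the class $\kappa$ in (5) has infinite order. Task (6) adds a summand $\Z$ to $H_1$.

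Each stage creates only countably many instances of these tasks. We can therefore schedule them so that (1) is done infinitely often, every instance of (2)--(5) is done at least once, and (6) is done exactly $j$ times. Let $X=\varprojlim X(T_n)$.

By Lemma \ref{lem:limit}, the maps $\varphi_n$ define a homomorphism $H_0(X)\to G$. It is surjective by (4) and injective by (5). The group $H_1(X)$ is free of rank $b(\Gamma)+n_0+j$.

A non-trivial element of $\Gamma$ which fixes a vertex fixes no tiling, as $\Gamma$ acts freely on tiles. Every other non-trivial element has positive translation length, so it fixes no point of $X$ by (2). Hence the action is free. By (3), every orbit meets each of the basic open sets of Lemma \ref{lem:limit}, so the action is minimal. A free minimal action of an infinite group on a compact space has no isolated points. Thus $X$ is a Cantor set, and Proposition \ref{prop:K} gives the stated $K$-theory.

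It remains to check amenability. Fix a vertex $p$. For each $r$, the maps of Proposition \ref{prop:amen}, pulled back to $X$, satisfy
\[ \|\nu^{gx}_p-g\nu^x_p\|_1=\|\nu^{gx}_p-\nu^{gx}_{gp}\|_1\leq 3\dist(p,gp)/r. \]
Choose orbit representatives in $\tree^0$, and send a vertex $q$ with representative $q_0$ to the uniform measure on the finite set $\{g:gq_0=q\}$. This extends to an equivariant contraction $\Prob(\tree^0)\to\Prob(\Gamma)$. Composing it with $x\mapsto\nu^x_p$ gives the required maps $\eta_r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:introvf}]
The conditions are necessary by Theorem \ref{thm:ggkn} and Corollary \ref{cor:nec}. If $A$ satisfies them, Theorem \ref{thm:main} gives an action whose crossed product has the same invariant as $A$. By Theorems \ref{thm:ggkn} and \ref{thm:kp}, this crossed product is isomorphic to $A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:introfree}]
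We have $D(\F_d)=\Z\langle1\rangle\cong\Z$ and $b(\F_d)=d$, so (1) is a special case of Theorem \ref{thm:introvf}.

For (2), we use the Pimsner--Voiculescu sequence (\cite{PV}). For any action of $\F_d$ on a compact space $Y$ and $i=0,1$, it gives an exact sequence
\begin{equation}\label{eq:pv}
0\to H_0(\F_d,K^i(Y))\to K_i(C(Y)\rtimes\F_d)\to H_1(\F_d,K^{1-i}(Y))\to0,
\end{equation}
whose first map is induced by the inclusion of $C(Y)$. Here $H_1(\F_d,M)$ and $H_0(\F_d,M)$ are the kernel and cokernel of the map $M^d\to M$, $(m_s)\mapsto\sum_s(m_s-sm_s)$, where $s$ runs over a basis of $\F_d$. The group $H_1(\F_d,K^0(Y))$ contains all $d$-tuples of multiples of $[1]$. Taking ranks at a point of $Y$, we see that $K_1(C(Y)\rtimes\F_d)$ surjects onto $\Z^d$. Together with Theorem \ref{thm:ggkn}, this proves necessity.

Conversely, write $K_1(A)\cong G_1\oplus\Z^d$. Theorem \ref{thm:main} gives a free, minimal, amenable Cantor action $\F_d\act X$ with invariant $(K_0(A),[1_A],\Z^d)$. Choose a compact space $Z$ with $K^0(Z)=\Z[1]$ and $K^1(Z)\cong G_1$. One can take the spectrum of the unitization of a separable commutative C$^*$-algebra with $K$-groups $(0,G_1)$, which exists by \cite[Section 23.10]{Bla}.

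Fix $x_0\in X$ and clopen sets $X=\Omega_0\supsetneq\Omega_1\supsetneq\cdots$ with intersection $\{x_0\}$. Let $(z_n)$ be a sequence in $Z$ all of whose tails are dense. Define $\psi:X-\{x_0\}\to Z$ to equal $z_n$ on $\Omega_n-\Omega_{n+1}$, and set
\[ Y=\big\{(x,\zeta)\in X\times Z^{\F_d}:\ \zeta(g)=\psi(gx)\text{ whenever }gx\neq x_0\big\}. \]
This set is closed, and $\F_d$ acts on it by $h(x,\zeta)=(hx,\zeta(\,\cdot\,h))$. The projection $Y\to X$ is equivariant, so this action is free and amenable. The fibers of the projection are copies of $Z$ over the orbit of $x_0$, and single points elsewhere.

Each set $\Omega_n-\Omega_{n+1}$ is uncountable, so it contains a point outside the orbit of $x_0$. The lifts of these points accumulate at every point of the fiber over $x_0$. Hence the one-point fibers are dense in $Y$. A non-empty closed invariant subset of $Y$ projects onto $X$, so it contains all of these fibers and equals $Y$. Thus the action on $Y$ is minimal.

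To compute $K^*(Y)$, write $Y$ as the inverse limit of its images $Y_B\subset X\times Z^B$, for finite non-empty $B\subset\F_d$. Partition $X$ into clopen sets, each containing exactly one of the points $g^{-1}x_0$ with $g\in B$. The part of $Y_B$ over such a set $\Omega$ is the union of a closed fiber $Z$, onto which it retracts, and an open copy of the zero-dimensional space $\Omega-\{g^{-1}x_0\}$. The resulting split exact sequence shows that pullback identifies $K^0(X)$ with $K^0(Y_B)$, and that restriction to the fibers identifies $K^1(Y_B)$ with $G_1^B$. In the limit,
\[ K^0(Y)=K^0(X),\qquad K^1(Y)=\bigoplus_{g\in\F_d}G_1, \]
where $\F_d$ permutes the summands freely and transitively. So $H_0(\F_d,K^1(Y))\cong G_1$ and $H_1(\F_d,K^1(Y))=0$.

Comparing \eqref{eq:pv} for $X$ and for $Y$, we find that $C(Y)\rtimes\F_d$ has the same $K_0$-group and unit as $C(X)\rtimes\F_d$. Its $K_1$-group contains $G_1$ with quotient $\Z^d$, so it is isomorphic to $K_1(A)$. Theorems \ref{thm:ggkn} and \ref{thm:kp} now give $C(Y)\rtimes\F_d\cong A$.
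\end{proof}

\begin{remark}
Taking $\varphi=0$ in Theorem \ref{thm:introvf}, we see that a unital UCT Kirchberg algebra with $[1]=0$ and $K_1\cong\Z^{\oplus\infty}$ arises from every group considered here, whatever its $K_0$-group. Suzuki proved this in \cite{Suz1}, with topologically free actions, when $K_0$ is the sum of $\Q/\Z$ and a torsion-free group of infinite rank. When $\Gamma$ has torsion, our obstruction uses that finite subgroups act freely. We do not determine the algebras which arise from topologically free actions of such groups.
\end{remark}

We close with two commensurable groups for which the answers differ.

\begin{example}
For $\Gamma=\mathrm{PSL}_2(\Z)\cong\Z/2*\Z/3$, we have $b(\Gamma)=0$ and $(D(\Gamma),\langle1\rangle)\cong(\Z,6)$. A unital UCT Kirchberg algebra thus comes from a free, minimal, amenable Cantor action of this group exactly when $K_1$ is free and $[1]\in6K_0$. The Cuntz algebra $\mathcal O_n$, for $2\leq n<\infty$, does so exactly when $n-1$ is coprime to $6$.

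For $\Gamma=\Z/2*\Z/2*\Z/2$, we again have $b(\Gamma)=0$, but now $(D(\Gamma),\langle1\rangle)\cong(\Z\oplus(\Z/2)^2,(2,0))$. An algebra with $K_1=0$ arises exactly when $[1]\in2K_0$ and $K_0$ contains $(\Z/2)^2$. An algebra with $K_0=0$ arises exactly when $K_1$ is free of rank at least $2$. In particular, no Cuntz algebra arises.
\end{example}

\end{document}
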